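\documentclass[11pt,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\cn}{div}
\DeclareMathOperator{\dist}{dist}
\def\eps{\varepsilon}
\def\xN{\mathbf{N}}
\def\xR{\mathbf{R}}
\def\xT{\mathbf{T}}
\def\xZ{\mathbf{Z}}
\def\bB{\mathbf{B}}
\def\un{\mathbf{1}}
\def\cK{\mathcal{K}}
\def\dx{\,\mathrm{d}x}
\def\dy{\,\mathrm{d}y}
\newcommand{\jp}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[The Hele-Shaw equation in the Sobolev scale]{Identities, critical well-posedness and norm inflation for the Hele-Shaw equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\ge2$ and $s\ge0$, the Hele-Shaw equation is well posed in $H^s(\xT^n)$ if and only if $s\le1$ or $s\ge1+n/2$. The positive results are global in time, require no smallness, and hold also for $n=1$. In particular, every initial surface in the critical space $H^{1+n/2}$, even with unbounded slope, gives rise to a unique global solution which is smooth for positive times. For $n\ge2$ and $1<s<1+n/2$, a generic solution is unbounded in $H^s$ on every interval $(0,T)$. The critical case relies on a family of Lyapunov functionals and maximum principles of arbitrary order.
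\end{abstract}

\maketitle

\section{Introduction}

Let a liquid occupy, at time $t$, the region $\{(x,y)\in\xT^n\times\xR\,;\,y<h(t,x)\}$, where $\xT^n=\xR^n/\xZ^n$. In the Hele-Shaw model, also called the one-phase Muskat problem, the velocity is divergence free and equal to $-\nabla_{x,y}(P+y)$, the pressure $P$ vanishes on the free surface, and this surface moves with the liquid. The system is equivalent to
\begin{equation}\label{HS}
\partial_th+G(h)h=0 .
\end{equation}
Here $G(h)\psi=(\partial_y\varphi-\nabla h\cdot\nabla\varphi)|_{y=h}$, where $\nabla=\nabla_x$ and $\varphi$ is the bounded harmonic function in $\{y<h\}$ with trace $\psi$. The scaling $h\mapsto\lambda^{-1}h(\lambda t,\lambda x)$ singles out the Sobolev exponent $1+n/2$.

Alazard, Meunier and Smets \cite[Theorem 2.1]{AMS} and Nguyen and Pausader \cite{NP} proved local well-posedness in $H^s$ for $s>1+n/2$. Alazard and Koch \cite{AK}, working on $\xR^n$, showed that these solutions are global and that the flow extends to rough data as a contraction in every $L^p$. Global Lipschitz or viscosity solutions were constructed by Dong, Gancedo and Nguyen \cite{DGN} and by Schwab, Tu and Turanova \cite{STT}. The smoothing of Lipschitz surfaces of moderate slope goes back to Choi, Jerison and Kim \cite{CJK}. At critical regularity, Nguyen \cite{Ng} treated small data in $\dot B^1_{\infty,1}$. For the two-phase Muskat problem with $n=1$, local results for large critical data were obtained by Alazard and Q.-H.~Nguyen \cite{AN} in $H^{3/2}$ (equal viscosities), and by Abels, Matioc and Walker \cite{AMW} in $B^{1+1/p}_{p,1}$. To our knowledge, the well-posedness of \eqref{HS} in $H^s$ had not been decided for any $s\in[1,1+n/2]$.

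The results below fall into two groups.
\begin{enumerate}
\item \textbf{The Cauchy problem:} we prove global well-posedness for $s=1+n/2$ and for $s=1$ in all dimensions, and ill-posedness for all intermediate exponents when $n\ge2$.
\item \textbf{Identities and Lyapunov functionals:} each derivative of $h$, of any order, can be corrected by nonlinear terms into a quantity which obeys a maximum principle and whose $L^p$-norms decay.
\end{enumerate}

\section{Main results}

\subsection{Cauchy problem}
For smooth $h_0$, let $S_th_0$ be the solution of \eqref{HS} at time $t$. The maps $S_t$ extend uniquely to a continuous semi-flow on $L^1(\xT^n)$ (see \cite{AK} and Proposition~\ref{P:flow}).

\begin{defi}
Let $s\ge0$. The equation \eqref{HS} is well posed in $H^s$ if the map $(t,h_0)\mapsto S_th_0$ is continuous from $[0,+\infty)\times H^s(\xT^n)$ to $H^s(\xT^n)$.
\end{defi}

\begin{theo}\label{T:main}
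Let $n\ge1$.

$i)$ If $s\ge1+n/2$, then \eqref{HS} is well posed in $H^s$. For every $h_0\in H^s(\xT^n)$, the function $h(t)=S_th_0$ is the unique solution with initial value $h_0$ in
$$
C^0([0,+\infty);H^s(\xT^n))\cap C^\infty((0,+\infty)\times\xT^n).
$$

$ii)$ If $0\le s\le1$, then \eqref{HS} is well posed in $H^s$.

$iii)$ Let $n\ge2$ and $1<s<1+n/2$. For all $h_*\in H^s(\xT^n)$ and $\eta>0$, there are $h_0\in C^\infty(\xT^n)$ and $t\in(0,\eta)$ such that
$$
\|h_0-h_*\|_{H^s}<\eta,\qquad \|S_th_0\|_{H^s}>1/\eta .
$$
For $h_0$ in a dense $G_\delta$ subset of $H^s(\xT^n)$, the function $t\mapsto S_th_0$ belongs to $L^\infty(0,T;H^s)$ for no $T>0$.
\end{theo}

\begin{rema}
The case $s>1+n/2$ is the periodic form of a result of \cite{AK}. The case $s<1$, and the boundedness of the flow in $H^1$, follow at once from the contraction estimates of that paper. At $s=1+n/2$ we do not claim the gain $L^2_tH^{s+1/2}$ near $t=0$, which \cite{AMS} obtains above this exponent.

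The classification is complete for $n\ge2$. For $n=1$, the range $1<s<3/2$ is \emph{not} settled here: the construction behind $iii)$ uses two horizontal directions.
\end{rema}

Statement $i)$ is a special case of a result in the little Zygmund space $c^1_*$, the closure of $C^\infty(\xT^n)$ in $B^1_{\infty,\infty}$. This space contains $C^1$ and $H^{1+n/2}$, as well as functions which are differentiable almost nowhere.

\begin{theo}\label{T:Z}
For $h_0\in c^1_*$, the function $S_th_0$ is a $C^\infty$ solution of \eqref{HS} for $t>0$. For every $s>0$, the map $(t,h_0)\mapsto S_th_0$ is continuous from $[0,+\infty)\times(H^s\cap c^1_*)$ to $H^s$.
\end{theo}

\subsection{Identities and Lyapunov functionals}
For $h$ smooth and $\alpha\in\xN^{n+1}\setminus\{0\}$, define $Q_\alpha(h)$ by
\begin{equation}\label{defQ}
\int_{\xT^n}Q_\alpha(h)\,\psi\dx=(-1)^{|\alpha|}\iint_{y<h(x)}\partial_{x,y}^\alpha\varphi\dy\dx\qquad(\psi\in C^\infty(\xT^n)),
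\end{equation}
where $\varphi$ is the bounded harmonic extension of $\psi$. These are smooth functions (see Lemma~\ref{L:structure}). For $|\alpha|=1$ they are $\partial_jh$ and $-G(h)h=\partial_th$. The operator $\partial_j^2$ gives
$$
\partial_j^2h+G(h)\Big(\frac{(\partial_jh)^2}{1+|\nabla h|^2}\Big)-\cn\Big(\frac{(\partial_jh)^2\,\nabla h}{1+|\nabla h|^2}\Big).
$$

\begin{theo}\label{T:Q}
Let $h$ be a smooth solution of \eqref{HS}. For every $\alpha\ne0$ and every convex function $\Phi\colon\xR\to\xR$, the quantities
$$
\int_{\xT^n}\Phi\big(Q_\alpha(h(t))\big)\dx\qquad\text{and}\qquad\sup_{\xT^n}\big(\pm Q_\alpha(h(t))\big)
$$
are non-increasing in $t$.
\end{theo}

For $|\alpha|=1$ one recovers the maximum principle of \cite{AMS} for $\nabla_{t,x}h$ and the decay of $\|\partial_jh\|_{L^p}$ from \cite{AK}. The proof combines Richardson's conservation of harmonic moments \cite{Ri} with a balayage.

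\subsection{Organisation of the paper}
Section~\ref{S:obs} collects known facts about the obstacle formulation. Theorem~\ref{T:Q} is proved in Section~\ref{S:id}. At critical regularity the slope may be unbounded and the Rayleigh--Taylor coefficient may degenerate. In Section~\ref{S:slope} we use the $Q_\alpha$ to obtain $C^m$ estimates whose constants depend on neither. In Section~\ref{S:wp} we interpolate these estimates with the $L^{3/2}$ contraction to prove Theorem~\ref{T:Z}, and we treat $s\le1$. Norm inflation is proved in Section~\ref{S:ill}.

\section{The obstacle problem}\label{S:obs}

Functions on the torus are viewed as periodic functions on $\xR^n$. We write $X=(x,y)$, $\Delta=\Delta_{x,y}$ and $\jp{\xi}=(1+|\xi|^2)^{1/2}$. Balls of $\xR^n$ and $\xR^{n+1}$ are denoted by $B_r(x)$ and $\bB_r(X)$. The value of the period plays no role in Sections~\ref{S:obs}--\ref{S:slope}.

Given a smooth solution $h$, set
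$$
f=h+t,\qquad\Omega_t=\{y<f(t,x)\},\qquad\Sigma_t=\partial\Omega_t,
$$
and let $\mu_t$ be the image of Lebesgue measure under $x\mapsto(x,f(t,x))$. In this frame the pressure $P(t)$ is the continuous function which is harmonic in $\Omega_t$ and zero elsewhere, with $P+y$ bounded in $\Omega_t$. The equation reads $\partial_tf=a\jp{\nabla f}^2$, where $a=-\partial_yP|_{\Sigma_t}>0$ is the Rayleigh--Taylor coefficient. Thus $\Omega_t$ and $P(t)$ increase with $t$, and $\Delta P=\partial_t\un_{\Omega_t}$. The Baiocchi--Duvaut transform $u(t)=\int_0^tP(\tau)\,\mathrm{d}\tau$ (see \cite{EJ,AK}) therefore satisfies
\begin{equation}\label{obs}
\Delta u=\un_{\Omega_t\setminus\Omega_0},\qquad u\ge0,\qquad\{u>0\}=\Omega_t .
\end{equation}
Harnack's inequality gives $\sup_{\bB_r(X)}u\le C(u(X)+r^2)$ for all $r$, whence
\begin{equation}\label{quad}
u\le C\dist(\cdot,\{u=0\})^2,\qquad|\nabla_{x,y}u|\le C\sqrt u .
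\end{equation}
We also use the standard non-degeneracy property \cite{Ca}:
\begin{equation}\label{nondeg}
X\in\Omega_t,\quad\bB_r(X)\cap\Omega_0=\emptyset\quad\Longrightarrow\quad\sup_{\bB_r(X)}u\ge\frac{r^2}{2n+2}.
\end{equation}

\begin{theo}[from \cite{Ca,KN}]\label{T:Caff}
Let $u\ge0$ solve $\Delta u=\un_{\{u>0\}}$ in $\bB_r(X)$, with $X\in\partial\{u>0\}$. Assume that $|\{u=0\}\cap\bB_\rho(X)|\ge\kappa|\bB_\rho|$ for some $\kappa>0$ and all $\rho\le r$. Then, in suitable orthonormal coordinates, $\partial\{u>0\}\cap\bB_{cr}(X)$ is the graph of a function $g$ with $|\nabla^kg|\le C_kr^{1-k}$ for all $k\ge1$. The constants $c$ and $C_k$ depend only on $n,\kappa$ and on $n,\kappa,k$ respectively.
\end{theo}

The next statement is essentially contained in \cite{AK}. We include a proof for the torus.

\begin{prop}\label{P:flow}
$i)$ Smooth data give global smooth solutions. For $t\ge\tau>0$, the norm $\|\nabla h(t)\|_{C^k}$ is bounded in terms of $k$, $\tau$, $\|\nabla h_0\|_{L^\infty}$ and a positive lower bound $a_0$ for $a(0,\cdot)$.

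$ii)$ For $1\le p\le\infty$ one has $\|S_th_0-S_tg_0\|_{L^p}\le\|h_0-g_0\|_{L^p}$. Hence $S_t$ extends to a continuous semi-flow on $L^p$, $p<\infty$, and on $C^0$.
\end{prop}

\begin{proof}
By \cite[Section 2]{AMS}, smooth solutions exist locally in time, are unique and obey the comparison principle. Moreover $\|\nabla h(t)\|_{L^\infty}$ does not increase and $\inf a(t,\cdot)$ does not decrease. So $\Sigma_t$ is uniformly Lipschitz and $f(t)-f(0)\ge a_0t$. Theorem~\ref{T:Caff} gives the bounds in $i)$. At any finite time the solution thus has a smooth limit, from which it can be continued.

For $ii)$ we use the argument of Crandall and Tartar \cite{CT}. The flow preserves the mean and commutes with the addition of constants. If $g\ge\max\{h_0,g_0+c\}$ is smooth, then $(S_th_0-S_tg_0-c)_+\le S_tg-S_tg_0-c$. Integrating and letting $g$ tend to this maximum, we get
$$
\int(S_th_0-S_tg_0-c)_+\dx\le\int(h_0-g_0-c)_+\dx .
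$$
This gives $ii)$ for $p=1,\infty$. For the other values, integrate against $c^{p-2}\,\mathrm{d}c$ on $(0,\infty)$.
\end{proof}

Applying $ii)$ to time translates gives, for smooth $h_0$,
\begin{equation}\label{time}
\|S_th_0-h_0\|_{L^\infty}\le t\|G(h_0)h_0\|_{L^\infty}.
\end{equation}

\section{Evolution of the higher derivatives}\label{S:id}

\subsection{Proof of Theorem~\ref{T:Q}}
Fix $t>0$, so that $\Sigma_0\subset\Omega_t$. For a continuous periodic function $g$, let $U_g$ be the bounded solution of $-\Delta U_g=g\mu_0$ in $\Omega_t$ which vanishes on $\Sigma_t$. Extend it by zero, and define $K_tg$ by
$$
\Delta U_g=(K_tg)\mu_t-g\mu_0,\quad\text{that is,}\quad K_tg=-\jp{\nabla f}\,\partial_\nu U_g|_{\Sigma_t},
$$
where $\nu$ is the outward unit normal. The operator $K_t$ preserves positivity. Differentiating \eqref{obs} in $y$ shows that
\begin{equation}\label{U1}
U_1=-\partial_yu,\qquad K_t1=1 .
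\end{equation}
If $\varphi$ is the harmonic extension of $\psi$ to $\Omega_t$, Green's formula gives
\begin{equation}\label{green}
\int_{\xT^n}\psi\,K_tg\dx=\int_{\xT^n}\varphi(x,f(0,x))\,g(x)\dx .
\end{equation}
In particular $K_t$ preserves the mean.

For $\alpha\ne0$, the function $\partial^\alpha\varphi$ is harmonic and decays exponentially as $y\to-\infty$. Since $u$ grows linearly and vanishes with its gradient on $\Sigma_t$, integration over a period yields
$$
\iint_{\Omega_t\setminus\Omega_0}\partial^\alpha\varphi\dy\dx=\iint_{\Omega_t}(\partial^\alpha\varphi)\,\Delta u\dy\dx=0 .
$$
With \eqref{defQ} and \eqref{green}, this means that
\begin{equation}\label{QK}
Q_\alpha(h(t))=K_tQ_\alpha(h(0)).
\end{equation}
The theorem follows from $K_tg\le\sup g$ and from Jensen's inequality $\Phi(K_tg)\le K_t\Phi(g)$, since the initial time is arbitrary.\qed

\subsection{Structure of the conserved quantities}
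Fix $k\ge2$, a unit vector $e\in\xR^n$ and $c\in\xR$. Let $Q^k_{e,c}$ be defined by \eqref{defQ} with $(\partial_e+c\,\partial_y)^k$ in place of $\partial^\alpha$. These quantities span the same space as the $Q_\alpha$ with $|\alpha|=k$, so they satisfy \eqref{QK}.

We call \emph{monomial of type $(w,d)$} an expression
\begin{equation}\label{mono}
\sigma(\nabla f)\,(\partial_ef-c)^p\,\partial^{\beta_1}f\cdots\partial^{\beta_q}f
\end{equation}
where $0\le p\le k$, $p+q\ge2$, $|\beta_i|\ge2$, $\sum(|\beta_i|-1)=d$, and $\sigma$ is a function independent of $f$ and $c$ such that $|\partial^\gamma\sigma(\xi)|\le C_\gamma\jp{\xi}^{w-p-q-|\gamma|}$ for all $\gamma$, uniformly in $e$.

\begin{lemm}\label{L:structure}
One has $Q^k_{e,c}(f)=\partial_e^kf+E+G(f)F$, where $E$ and $F$ are finite sums of monomials of types $(1,k-1)$ and $(0,k-2)$ respectively. For $k=2$,
$$
F=\jp{\nabla f}^{-2}(\partial_ef-c)^2,\qquad E=-\cn(F\nabla f).
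$$
\end{lemm}

\begin{proof}
Extend $\varphi$ smoothly across the surface. Translating the domain by $-\lambda(e,c)$ and using Fa\`a di Bruno's formula, we find
$$
\int Q^k_{e,c}\,\psi\dx=\frac{\mathrm{d}^k}{\mathrm{d}\lambda^k}\Big|_{\lambda=0}\int\!\!\int_{f(x)}^{f(x+\lambda e)-\lambda c}\varphi\dy\dx=\sum_{j=1}^k\int b_j\,\mathcal B^{j-1}\psi\dx .
$$
Here $\mathcal B\psi=\partial_y\varphi|_{y=f}$, $b_1=\partial_e^kf$, and for $j\ge2$ the coefficient $b_j$ is a sum of monomials of type $(j,k-j)$. The chain rule gives the classical identities (see \cite[Section 5.1]{AMS})
$$
\mathcal B\psi=\jp{\nabla f}^{-2}\big(G(f)\psi+\nabla f\cdot\nabla\psi\big),\qquad G(f)\mathcal B\psi=-\cn\big(\nabla\psi-(\mathcal B\psi)\nabla f\big).
$$
As $G(f)$ is self-adjoint, it follows that $\mathcal B^*(E+G(f)F)=E'+G(f)F'$, with
$$
F'=\jp{\nabla f}^{-2}(E-\nabla f\cdot\nabla F),\qquad E'=-\cn(F'\nabla f)-\Delta_xF .
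$$
A derivative changes the type $(w,d)$ into $(w,d+1)$. So, if $E,F$ have types $(w,d)$ and $(w-1,d-1)$, then $E',F'$ have types $(w-1,d+1)$ and $(w-2,d)$. Apply this $j-1$ times, starting from $(E,F)=(b_j,0)$.
\end{proof}

\section{Estimates independent of the slope}\label{S:slope}

We fix an integer $m\ge4$. In this section $C$ depends only on $n$ and $m$.

\subsection{Harmonic functions below a flat graph}
We say that $f$ is \emph{$(\eps,R)$-flat} if, for all $x$ and $0<r\le R$, there is an affine function $L_{x,r}$ with $|f-L_{x,r}|\le\eps r$ on $B_r(x)$. Let $\Omega=\{y<f\}$ and $\Sigma=\partial\Omega$. Harmonic functions which vanish on $\Sigma$ are extended by zero.

\begin{lemm}\label{L:growth}
There is $\eps_0=\eps_0(n)\in(0,1/100)$ with the following properties. Let $f$ be $(\eps_0,R)$-flat, $X\in\Sigma$ and $0<r\le\rho\le R$.

$i)$ If $U\ge0$ is harmonic in $\Omega\cap\bB_\rho(X)$ and vanishes on $\Sigma\cap\bB_\rho(X)$, then
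$\sup_{\bB_r(X)}U\le C(r/\rho)^{3/4}\sup_{\bB_\rho(X)}U$.

$ii)$ If $U\ge0$ is harmonic in $\Omega$ and vanishes on $\Sigma$, and if $\rho\le\eps_0R$, then
$\sup_{\bB_\rho(X)}U\le C(\rho/r)^{5/4}\sup_{\bB_r(X)}U$.
\end{lemm}

\begin{proof}
This is a standard property of Reifenberg flat domains \cite{KT}. In $\bB_\rho(X)$, the set $\Omega$ lies between two parallel half-spaces whose boundaries are within $2\eps_0\rho$ of $X$. Let $X_\rho$ be the point at distance $\rho/2$ from $X$ along their inner normal. Barriers in these half-spaces give, for $4\eps_0\le\theta\le1/4$,
$$
C^{-1}\theta\,U(X_\rho)\le\sup_{\bB_{\theta\rho}(X)}U\le C\theta\sup_{\bB_\rho(X)}U .
$$
The domain is non-tangentially accessible at scales below $R/C$, with dimensional constants \cite{KT}. In case $ii)$, the Carleson estimate \cite{JK} thus gives $\sup_{\bB_\rho(X)}U\le CU(X_\rho)$. Choose $\theta$ small, then $\eps_0$, and iterate.
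\end{proof}

A smooth periodic function $f$ is called \emph{$(\eps,R)$-admissible} if
$$
f\text{ is $(\eps,R)$-flat},\qquad|\nabla^2f|\le\eps,\qquad\jp{\nabla f}\le(\log R)^2 .
$$
We always assume that $\eps\le\eps_0$ and that $R$ is large, depending on $\eps$. The slopes of the affine approximations at consecutive dyadic scales differ by at most $C\eps$. Hence
\begin{equation}\label{log}
|\nabla f-\nabla L_{x,r}|\le C\eps\log r\quad\text{on }B_r(x),\qquad2\le r\le R .
\end{equation}
Set $[z]=\min\{|z|,R\}$ and $\kappa=1/(2m+4)$. Using $(\log R)^2\le\eps R^\kappa$ when $|z|\ge R$, we deduce that
\begin{equation}\label{holder}
|\nabla f(x+z)-\nabla f(x)|\le C\eps\min\{|z|,[z]^\kappa\}\qquad\text{for all }x,z .
\end{equation}
Also, $\Omega$ has an exterior unit ball at each $X\in\Sigma$. Let $U$ be harmonic in $\Omega\cap\bB_r(X)$ and vanish on $\Sigma\cap\bB_r(X)$. A barrier and Lemma~\ref{L:growth} $i)$ give
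\begin{equation}\label{lip}
|U(Y)|\le C|Y-X|\max\{r^{-1},r^{-3/4}\}\sup_{\bB_r(X)}|U|\qquad(|Y-X|<\min\{r,1\}),
\end{equation}
provided that either $r\le1$, or $r\le R$ and $U\ge0$.

\begin{lemm}\label{L:DN}
Let $f$ be $(\eps_0,R)$-admissible, $x\in\xR^n$ and $0<\rho\le1$. Let $F$ be a smooth periodic function such that $|\nabla F(x)|\le\Lambda$ and
\begin{align*}
|F(x+z)-F(x)-\nabla F(x)\cdot z|&\le\Lambda\rho^{-1/2}|z|^{3/2}&&\text{for }|z|\le\rho,\\
|F(x+z)-F(x)|&\le\Lambda\rho^{1/2}[z]^{1/2}&&\text{for }|z|\ge\rho .
\end{align*}
Then $|G(f)F(x)|\le C\Lambda\jp{\nabla f(x)}$.
\end{lemm}

\begin{proof}
We must bound by $C\Lambda$ the normal derivative at $X=(x,f(x))$ of the harmonic extension. Let $d\ge|z|$ be the distance from $X$ to the point of $\Sigma$ above $x+z$. Write $F(x+z)-F(x)=F_0+F_1$, with $F_0=(\nabla F(x)\cdot z)\un_{d<\rho}$.

The harmonic extension of $F_0$, minus the linear function $\nabla F(x)\cdot z$, vanishes on $\Sigma\cap\bB_\rho(X)$ and is bounded by $2\Lambda\rho$ in this ball. So \eqref{lip} handles $F_0$. Next,
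$$
|F_1|\le2\Lambda\min\big\{\rho^{-1/2}d^{3/2},\ \rho^{1/2}d^{1/2},\ \rho^{1/2}R^{1/2}\big\}.
$$
Apply \eqref{lip} to the harmonic measure of $\Sigma\setminus\bB_r(X)$ for each dyadic $r\le R$. The contribution of $F_1$ is then at most
$$
C\Lambda\Big(\sum_{r\le\rho}\rho^{-1/2}r^{1/2}+\sum_{\rho\le r\le1}\rho^{1/2}r^{-1/2}+\sum_{r\ge1}r^{-1/4}\Big)\le C\Lambda .\qedhere
$$
\end{proof}

\subsection{The a priori estimate}

\begin{prop}\label{P:apriori}
For $0<\eps\le\eps_0$ there are $\delta\in(0,\eps)$ and $R_0$ such that the following holds for $R\ge R_0$. Let $f=h+t$, where $h$ is a smooth periodic solution, and let $t>0$. Assume that $f(\tau)$ is $(\eps,R)$-admissible for $0\le\tau\le t$. Assume also that $f_0=f(0)$ is $(\delta,R)$-admissible, and that $f_0=\sum_{i\ge0}f_{0,i}$ in $C^\infty$, with
\begin{equation}\label{blocks}
\|\nabla^lf_{0,i}\|_{L^\infty}\le\delta_i2^{i(l-m)}\quad(2\le l\le m+1),\qquad\sum\delta_i\le\delta .
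\end{equation}
Then $|\nabla^2f(t)|\le C\eps^2$ and $|\nabla^kf(t)|\le C$ for $3\le k\le m$.
\end{prop}

\begin{proof}
Let $2\le k\le m$. In a monomial \eqref{mono}, set $\tilde\sigma(\xi)=\sigma(\xi)(\xi\cdot e-c)^p$, so that
$$
|\partial^\gamma\tilde\sigma(\xi)|\le C\big(1+|c|/\jp{\xi}\big)^m\jp{\xi}^{w-q-|\gamma|}\qquad(|\gamma|\le2).
$$
Suppose that $w=0$ and $q+|\gamma|\ge1$. Let $g$ stand for $f_0$ or $f(t)$, and let $\xi$ lie on the segment from $\nabla g(x)$ to $\nabla g(x+z)$. By \eqref{holder}, $\jp{\xi}^{-1}\le C(1+[z])^\kappa\jp{\nabla g(x)}^{-1}$. Therefore
\begin{equation}\label{coef}
|\partial^\gamma\tilde\sigma(\xi)|\le C\Big(1+\frac{|c|}{\jp{\nabla g(x)}}\Big)^m\,\frac{(1+[z])^{1/2-\kappa}}{\jp{\nabla g(x)}} .
\end{equation}

\emph{Step 1: the initial time.} Set $M_0=\jp{\nabla f_0}$. We claim that, for all $e$, $c$ and $x$,
\begin{equation}\label{Q0}
|Q^k_{e,c}(f_0)(x)|\le C\delta\,\theta^m,\qquad\theta=1+|c|/M_0(x).
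\end{equation}
The derivatives of $f_0$ of order $2$ to $m$ are bounded by $\delta$. This handles $\partial_e^kf_0$, and also $E$, whose monomials have $w=1\le q$.

Consider a monomial of $F$. If all $|\beta_i|\le m-2$, then \eqref{coef} shows that Lemma~\ref{L:DN} applies with $\rho=1$ and $\Lambda=C\delta\theta^m/M_0(x)$. (When $q=0$, use the mean value theorem and \eqref{holder} with $\delta$ in place of $\eps$.) Otherwise the monomial is $\tilde\sigma(\nabla f_0)\partial^\beta f_0$ with $|\beta|=m-1$. Then Lemma~\ref{L:DN} applies to $\tilde\sigma(\nabla f_0)\partial^\beta f_{0,i}$ with $\rho=2^{-i}$ and $\Lambda=C\delta_i\theta^m/M_0(x)$. Summing over $i$ proves \eqref{Q0}.

From now on we fix $x$ and set
$$
X=(x,f(t,x)),\qquad M=\jp{\nabla f(t,x)},\qquad r=\eps^{-2}M^{2m},\qquad\rho=r^{16}.
$$
Since $M\le(\log R)^2$, we have $2\rho\le\eps_0R$ if $R_0$ is large.

\emph{Step 2: the case $\dist(X,\Omega_0)\ge r$.} By flatness, Theorem~\ref{T:Caff} applies in $\bB_r(X)$. The unit normal $\nu=(\nu_x,\nu_y)$ thus has an extension near $X$ whose derivatives of order $1$ to $m$ are bounded by $C/r$. Now $\nabla f=-\nu_x/\nu_y$, and $\partial_j$ acts on traces as $\partial_j-(\nu_j/\nu_y)\partial_y$. As $\nu_y(X)=1/M$, we obtain
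\begin{equation}\label{far}
|\nabla^kf(t,x)|\le CM^{2k-1}/r\le C\eps^2 .
\end{equation}

\emph{Step 3: the case $\dist(X,\Omega_0)<r$.} We claim that
\begin{equation}\label{weight}
K_t(M_0^{-m})(x)\le C_\eps M^{-m}.
\end{equation}
Let $L$ and $L_0$ be the affine approximations of $f(t)$ and $f_0$ on $B_\rho(x)$. Since $f(t)\ge f_0$, we have $L-L_0\ge-2\rho$ on this ball. Since $\Sigma_0$ meets $\bB_r(X)$, there is a point of $B_r(x)$ where $f(t)-f_0\le Cr(M+\log r)$, and there $L-L_0\le C\rho$. Hence $|\nabla L-\nabla L_0|\le C$. By \eqref{log},
$$
M_0\ge\max\{1,M-C\log\rho\}\ge c_\eps M\quad\text{on }B_\rho(x).
$$
So $g=\big(M_0^{-m}-(c_\eps M)^{-m}\big)_+$ vanishes on $B_\rho(x)$, and it suffices to bound $K_tg(x)$.

The function $U_g$ is harmonic in $\Omega_t\cap\bB_\rho(X)$. Since $0\le g\le1$, \eqref{U1} and \eqref{quad} give $0\le U_g\le C\sqrt u$. For each $\tau\le t$, the surface $\Sigma_\tau$ meets $\bB_r(X)$. Lemma~\ref{L:growth} $ii)$ and the subharmonicity of $P(\tau)$ then give
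$$
\sup_{\bB_\rho(X)}P(\tau)\le C\Big(\frac\rho r\Big)^{5/4}\frac1{|\bB_{3r}|}\iint_{\bB_{3r}(X)}P(\tau)\dy\dx .
$$
Integrating in $\tau$ and using \eqref{quad}, we get $u\le C\rho^{5/4}r^2$ on $\bB_\rho(X)$. By \eqref{lip},
$$
K_tg(x)\le CM\rho^{-3/4}\rho^{5/8}r=CM/r\le CM^{-m},
$$
which proves \eqref{weight}.

We now choose $c=\partial_ef(t,x)$, so that $|c|\le M$. By \eqref{QK}, \eqref{Q0} and \eqref{weight}, for $\delta$ small,
\begin{equation}\label{Qt}
|Q^k_{e,c}(f(t))(x)|\le C_\eps\delta\le\eps^2 .
\end{equation}

\emph{Step 4: conclusion.} Let $x$ and $c$ be as in Step 3, and write $f$ for $f(t)$. For $k=2$, the functions $E$, $F$ and $\nabla F$ vanish at $x$. By \eqref{holder},
$$
|F(x+z)|\le C\eps^2M^{-1}\min\{|z|^2,[z]^{1/2}\}.
$$
Lemma~\ref{L:DN} and \eqref{Qt} give $|\partial_e^2f(x)|\le C\eps^2$. Together with \eqref{far}, this is the bound on $\nabla^2f$.

Let $k\ge3$, and assume that the derivatives of $f$ of order $2$ to $k-1$ are bounded by $C$ everywhere. Set $A=1+\|\nabla^kf\|_{L^\infty}$. By interpolation, these derivatives have $C^{1/2}$ norm at most $CA^{1/2}$. A monomial of $E$ which does not vanish at $x$ has $p=0$, hence $q\ge2$ and all $|\beta_i|\le k-1$. So $|E(x)|\le C$.

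The monomials of $F$ have $q\ge1$. By \eqref{coef}, they are bounded by $CM^{-1}(1+[z])^{1/2}$ at $x+z$. On $B_1(x)$, the factor $\tilde\sigma(\nabla f)$ has $C^1$ norm at most $C/M$ and $C^{3/2}$ norm at most $CA^{1/2}/M$. There are two cases.
\begin{itemize}
\item If $q\ge2$, then all $|\beta_i|\le k-2$, and the monomial has $C^{3/2}(B_1(x))$ norm at most $CA^{1/2}/M$.
\item If $q=1$, then $p\ge1$. So $\tilde\sigma(\nabla f)$ vanishes at $x$, while the other factor is bounded by $C$ and has $C^{1/2}$ norm at most $CA^{1/2}$.
\end{itemize}
In both cases Lemma~\ref{L:DN} applies at $x$, at unit scale, with $\Lambda=CA^{1/2}/M$. Hence $|\partial_e^kf(x)|\le CA^{1/2}$. By \eqref{far}, this holds for all $x$ and $e$. Polarization gives $A\le CA^{1/2}$, so $A\le C$.
\end{proof}

\section{Well-posedness of the Cauchy problem}\label{S:wp}

\subsection{Tame estimates in the Zygmund class}
We use the periodic Meyer wavelets \cite{Me}, and write
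$$
h=\hat h(0)+\sum_{j\ge0}h_{(j)},\qquad h_{(j)}=\sum_{I\in\mathcal I_j}c_I\psi_I,\qquad\|\psi_I\|_{L^2}^2=2^{-jn}.
$$
Set $\beta_j(h)=\max_{I\in\mathcal I_j}|c_I|$. Recall that $\|\nabla^lh_{(j)}\|_{L^\infty}\le C_l2^{jl}\beta_j(h)$ and that
$$
\|h\|_{H^s}^2\simeq|\hat h(0)|^2+\sum_{j,I}2^{j(2s-n)}|c_I|^2,\qquad\|h\|_{B^1_{\infty,\infty}}\simeq|\hat h(0)|+\sup_j2^j\beta_j(h).
$$
Interpolation between $L^1$ and $L^2$ gives
\begin{equation}\label{L32}
\Big\|\sum c_I\psi_I\Big\|_{L^{3/2}}^{3/2}\le C\sum_{j,I}2^{-jn}|c_I|^{3/2}.
\end{equation}
Every compact subset of $c^1_*$ lies in a set of the form
$$
\cK=\{h\,;\,|\hat h(0)|\le\omega_0,\ \beta_j(h)\le\omega_j2^{-j}\text{ for all }j\},\qquad\omega_j\searrow0 .
$$
We fix such a set. It is stable under the removal of wavelet coefficients. For dyadic $N$, let $h^N$ be the truncation of $h$ to the levels $2^j\le N$. As $N\to\infty$, uniformly on $\cK$,
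\begin{equation}\label{trunc}
N\|h-h^N\|_{L^\infty}\to0,\quad N^{1-l}\|\nabla^lh^N\|_{L^\infty}\to0\ \ (l\ge2),\quad\|\nabla h^N\|_{L^\infty}=O(\log N).
\end{equation}

\begin{prop}\label{P:tame}
Let $m\ge4$. There are positive constants $\delta'$, $C$, $T$ and a dyadic number $N_1$ such that the following holds for $0\le t\le T$.

$i)$ If $N\ge N_1$ is dyadic, $h_0\in\cK$ is smooth and $\sum_{2^j>N}2^{jm}\beta_j(h_0)\le\delta'N^{m-1}$, then $\|\nabla^mS_th_0\|_{L^\infty}\le CN^{m-1}$.

$ii)$ For all $h_0\in\cK$, the function $S_th_0$ is $(\eps_0,N_1^{-1/2})$-flat.
\end{prop}

\begin{proof}
Fix $\eps=10\eta\le\eps_0$ so small that $C\eps^2\le\eta$ in Proposition~\ref{P:apriori}. Let $h_0$ and $N$ be as in $i)$, and set
$$
f(\tau,x)=N(S_{\tau/N}h_0)(x/N)+\tau,\qquad R=N^{1/2}.
$$
Let $f_{0,0}$ and $f_{0,i}$ be the rescalings of $h_0^N$ and of the block of level $2^j=2^iN$. If $\delta'$ is small and $N_1$ is large, \eqref{trunc} shows that $f_0$ is $(\delta,R)$-admissible and satisfies \eqref{blocks}, where we may assume $\delta\le\eta$. The bound $\jp{\nabla f}\le(\log R)^2$ persists in time, by the maximum principle for the slope.

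We prove by induction on $N\ge N_1$ that, for all such $h_0$,
\begin{equation}\label{ind}
\|\nabla^2S_th_0\|_{L^\infty}\le\eta N\qquad(0\le t\le T).
\end{equation}
By continuity in time, we may assume the bound $2\eta N$ on $[0,t]$. Let $\tau\le t$. This bound gives the flatness of $S_\tau h_0$, with constant $\eps$, at the scales $r\le1/N$.

For $1/N\le r\le N_1^{-1/2}$, choose a dyadic $N'<N$ with $1/4<N'r\le1/2$. By contraction and \eqref{trunc}, $\|S_\tau h_0-S_\tau h_0^{N'}\|_{L^\infty}\le\eta/N'$. If $N'\ge N_1$, the induction hypothesis gives $|\nabla^2S_\tau h_0^{N'}|\le\eta N'$. If $N'<N_1$, we use instead
$$
|\nabla^2h_0^{N'}|\le\eta N',\qquad\|S_\tau h_0^{N'}-h_0^{N'}\|_{L^\infty}\le\eta/N' .
$$
The last bound follows from \eqref{time} if $T$ is small, depending on $N_1$ and $\cK$. In both cases, on any ball of radius $r$, the function $S_\tau h_0$ is within $2\eta/N'+\eta N'r^2\le\eps r$ of an affine function.

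Proposition~\ref{P:apriori} therefore applies to $f$, and gives \eqref{ind} and $i)$. Once \eqref{ind} is known for all $N$, the preceding paragraph applies to every $h_0\in\cK$ and every $r\le N_1^{-1/2}$. This proves $ii)$.
\end{proof}

\begin{prop}\label{P:smooth}
For $\tau>0$, the set $\{S_th_0\,;\,t\ge\tau,\ h_0\in\cK\}$ is bounded in every $C^k$.
\end{prop}

\begin{proof}
By density we may assume that $h_0$ is smooth. Take $T$ and $N_1$ from Proposition~\ref{P:tame} with $m=4$. Set $t_0=\min\{T,\tau/2\}$ and $r_0=\eps_0N_1^{-1/2}$, and let $X_0\in\Sigma_0$.

The set $\Omega_0$ contains a ball of radius $r_0/4$ inside $\bB_{r_0}(X_0)$, and all its downward translates. Since $P(0)\ge\min h_0-y$, Harnack's inequality gives $\sup_{\bB_{r_0}(X_0)}P(0)\ge c$. As $u(t_0)\ge t_0P(0)$, Lemma~\ref{L:growth} $ii)$ yields
$$
\sup_{\bB_r(X_0)}u(t_0)\ge c\,t_0\,r^{5/4}\qquad(r\le r_0).
$$
Comparing with \eqref{quad}, we get $\dist(\Sigma_0,\Sigma_{t_0})\ge\min\{r_0,ct_0^{4/3}\}$. By flatness and Theorem~\ref{T:Caff}, the hypersurfaces $\Sigma_{t_0}$ are uniformly smooth.

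It remains to bound their slopes. Suppose that $M=|\nabla f(t_0,x)|$ is large. The tangent plane at $X=(x,f(t_0,x))$ contains a point $X+(z,M^{-1})$ with $|z|=M^{-2}$, and this point is within $CM^{-2}$ of $\Sigma_{t_0}$. Now $\cK$ is bounded in $C^{3/4}$, hence so is $S_{t_0}\cK$, by contraction applied to translates. It follows that $M^{-1}\le CM^{-3/2}$, so $M\le C$.

Thus $S_{t_0}h_0$ is bounded in every $C^k$. Hopf's lemma bounds $a(t_0,\cdot)$ from below, and we conclude by Proposition~\ref{P:flow} $i)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Z} and of Theorem~\ref{T:main} $i)$}
Smoothness for $t>0$ follows from Proposition~\ref{P:smooth} and the semigroup property. If $h\in C^0([0,\infty);L^2)$ is any solution which is smooth for $t>0$, then $h(t)=S_{t-\tau}h(\tau)$ tends to $S_th(0)$ as $\tau\to0$. This proves uniqueness.

The semi-flow is continuous in $L^2$. It therefore suffices to show that, if $\mathcal H\subset\cK$ is compact in $H^s$, then $\bigcup_{t\ge0}S_t\mathcal H$ is relatively compact in $H^s$. We use a nonlinear interpolation argument, in the spirit of \cite{Ta,ABITZ}.

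Set $\gamma=4s$, and take $T$ from Proposition~\ref{P:tame} with $m>\gamma$. By Proposition~\ref{P:smooth} we may assume $t\le T$. For $h\in\mathcal H$ and dyadic $\lambda\ge1$, let $h_\lambda\in\cK$ be obtained from $h$ by removing the coefficients with $|c_I|>\lambda2^{-j\gamma}$, $I\in\mathcal I_j$. The truncation $g$ of $h_\lambda$ at level $j$ satisfies
$$
\|h_\lambda-g\|_{L^\infty}\le C\lambda2^{-j\gamma},\qquad\sum_i2^{im}\beta_i(g)\le C\lambda2^{j(m-\gamma)}.
$$
Proposition~\ref{P:tame} $i)$, with $N^{m-1}\simeq\lambda2^{j(m-\gamma)}$, gives $|\nabla^mS_tg|\le C\lambda2^{j(m-\gamma)}$. Let $\Delta_j$, $j\ge1$, be the Littlewood--Paley projections. By the $L^\infty$ contraction, $|\Delta_jS_th_\lambda|\le C_0\lambda2^{-j\gamma}$. Hence
$$
g_j:=|\Delta_jS_th|\le C_0\lambda2^{-j\gamma}+C\mathcal Mb_\lambda,\qquad b_\lambda=S_th-S_th_\lambda,
$$
where $\mathcal M$ is the Hardy--Littlewood maximal operator.

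Fix a dyadic $\Lambda\ge1$. For each $(j,x)$, either $g_j(x)\le2C_0\Lambda2^{-j\gamma}$, or there is a dyadic $\lambda\ge\Lambda$ with $2C_0\lambda<2^{j\gamma}g_j(x)\le4C_0\lambda$. In the second case,
$$
\lambda2^{-j\gamma}\le C\mathcal Mb_\lambda(x)\qquad\text{and}\qquad2^{2sj}g_j(x)^2\le C\lambda^{1/2}(\lambda2^{-j\gamma})^{3/2}.
$$
For fixed $\lambda$ and $x$, the sum over these $j$ is geometric, so it is at most $C\lambda^{1/2}(\mathcal Mb_\lambda(x))^{3/2}$. The maximal theorem, the $L^{3/2}$ contraction and \eqref{L32} now give
\begin{align*}
\sum_{j\ge J}2^{2sj}\|g_j\|_{L^2}^2&\le C\Lambda^22^{-6sJ}+C\sum_{\lambda\ge\Lambda}\lambda^{1/2}\|h-h_\lambda\|_{L^{3/2}}^{3/2}\\
&\le C\Lambda^22^{-6sJ}+C\sum_{2^{j\gamma}|c_I|>\Lambda}2^{j(2s-n)}|c_I|^2 .
\end{align*}
The last sum involves only levels with $2^{j\gamma}>\Lambda/\omega_0$. It thus tends to $0$ as $\Lambda\to\infty$, uniformly on $\mathcal H$. Choosing $\Lambda$ and then $J$, we see that the high frequencies of $S_th$ are uniformly small in $H^s$. This is the required compactness.

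Since $H^s$ embeds in $c^1_*$ for $s\ge1+n/2$, Theorem~\ref{T:main} $i)$ follows.\qed

\subsection{Proof of Theorem~\ref{T:main} $ii)$}
The case $s=0$ is Proposition~\ref{P:flow}. For $0<s<1$, the squared $\dot H^s$ seminorm is equivalent to $\int\|h(\cdot+z)-h\|_{L^2}^2|z|^{-n-2s}\,\mathrm{d}z$. The flow does not increase the integrand, so continuity follows from the $L^2$ continuity and dominated convergence.

Let $s=1$. By a diagonal argument, it suffices to consider smooth data $h_0^k\to h_0$ in $H^1$ and positive times $t_k\to t$. Then $f^k=S_{t_k}h_0^k+t_k$ tends to $f=S_th_0+t$ in $L^2$. By Theorem~\ref{T:Q} with $\Phi(\xi)=(|\xi|-\lambda)_+^2$, the functions $|\nabla f^k|^2$ are equi-integrable. Fix $j$. Along a subsequence, $f^k\to f$ and $h_0^k\to h_0$ almost everywhere, and $|\partial_jf^k-\partial_jf|$ converges weakly in $L^2$ to some $\varrho\ge0$. It is enough to prove that $\varrho=0$.

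By \eqref{obs} and \eqref{quad}, we may assume that the associated functions $u^k$ converge in $C^1_{\rm loc}$. The limit $u\ge0$ satisfies $\Delta u=\un_{\{h_0<y<f\}}$ and vanishes almost everywhere on $\{y>f\}$. For $D=\partial_j+c\,\partial_y$, we have, with obvious notation, $\Delta Du^k=(\partial_jf^k-c)\mu^k_{t_k}-(\partial_jh_0^k-c)\mu_0^k$. It follows that
$$
\Delta|Du^k|\ge|\partial_jf^k-c|\,\mu^k_{t_k}-|\partial_jh_0^k-c|\,\mu_0^k .
$$
Indeed, inside the fluid this is Kato's inequality. Near the free surface, $Du^k$ is harmonic and smooth on one side and zero on the other, so the normal derivative of $|Du^k|$ jumps by the absolute value of the jump for $Du^k$. Testing against $0\le\zeta\in C_c^\infty(\xR^{n+1})$ and passing to the limit, we get
\begin{equation}\label{kato}
\int\varrho\,\zeta(x,f)\dx\le\int|\partial_jf-c|\,\zeta(x,f)\dx+\int|\partial_jh_0-c|\,\zeta(x,h_0)\dx+\iint|Du||\Delta\zeta|\dy\dx .
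\end{equation}

Almost every $x_0$ has the following properties: it is a Lebesgue point of $\varrho$, $\nabla f$ and $\nabla h_0$; both $f$ and $h_0$ are approximately differentiable there; and $\nabla f(x_0)=\nabla h_0(x_0)$ if $f(x_0)=h_0(x_0)$. Take $X_0=(x_0,f(x_0))$, $c=\partial_jf(x_0)$ and $\zeta=\zeta_1((\cdot-X_0)/r)$ with $\zeta_1(0)>0$. As $r\to0$, the left side of \eqref{kato} is $(c_0\varrho(x_0)+o(1))r^n$ with $c_0>0$, and the first two terms on the right are $o(r^n)$.

The functions $r^{-2}u(X_0+r\,\cdot)$ are relatively compact in $C^1_{\rm loc}$. Any limit vanishes above the tangent plane of $f$ and has constant Laplacian, $0$ or $1$, below it. By unique continuation it depends only on the signed distance to this plane, so it is annihilated by $D$. The last term of \eqref{kato} is thus $o(r^n)$ as well, and $\varrho(x_0)=0$.\qed

\section{Norm inflation}\label{S:ill}

We now prove Theorem~\ref{T:main} $iii)$. The initial surface contains a wall of slope $1/\eps$, which carries almost all of its $H^s$ norm. In a time of order $\eps$, the profile of the wall is reshaped by the flux that reaches it. We prescribe this flux by drilling a row of thin wells behind the wall, at a cost independent of $\eps$. The wells act as a partially absorbing screen, as in the work of Cioranescu and Murat \cite{CM}.

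There are three parameters, chosen in this order: $J$ large, $\ell$ small and $\eps$ small. The constants $c$ and $C$ are independent of them. We write $x=(x_1,x')$.

\subsection{The screen}
Let $\mathcal G$ be the Green function of the half-cylinder $\{\xi_1<0\}\times\xR/\xZ$ with pole $(-1,0)$. Set
$$
k(\xi_2)=-\partial_1\mathcal G(0,\xi_2)>0,\qquad\phi=|\xi_1|/\mathcal G .
$$
Fix $b_*>0$ so small that $b_*k\le1/2$ and $\{\phi\le b_*\}\subset\{-2\le\xi_1\le-1/2\}$. For $0<b\le b_*$, the function $V_b=(|\xi_1|-b\,\mathcal G)_+$ is harmonic on $\{V_b>0\}=\{\phi>b\}$, and $0\le|\xi_1|-V_b\le C$. Set
$$
b(y)=\frac{b_*}{10}\Big(2y+\frac{\sin Jy}J\Big)\qquad(1\le y\le4).
$$
Choose a smooth non-decreasing function $\vartheta$, equal to $1/2$ near $0$ and to $5$ on $[b_*,\infty)$, such that $\vartheta(b(y))=y$ on $[1,4]$. Let $\chi(x)$ and $\chi_1(x')$ be compactly supported cut-off functions with values in $[0,1]$, such that $\chi=1$ for $|x|\le3$, $\chi_1=1$ for $|x'|\le1$ and $\chi_1=0$ for $|x'|\ge2$. Define
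$$
H^0=5\chi\un_{x_1<0},\qquad H^\ell=H^0+w^\ell,\qquad w^\ell=\chi_1(x')\Big(\vartheta\big(\phi(\tfrac{x_1}\ell,\tfrac{x_2}\ell)\big)-5\Big)\un_{x_1<0}.
$$
The function $w^\ell$ is smooth and supported in $\{-2\ell\le x_1\le-\ell/2\}$.

For $\ell\ge0$, the complement of the open set $\Omega^\ell=\{y<H^\ell\}$ has positive density at each boundary point. Let $P^\ell$ be the continuous function which is harmonic in $\Omega^\ell$ and zero elsewhere, with $P^\ell+y$ bounded in $\Omega^\ell$. By comparison with its translates, it is non-increasing in $y$. We consider the part of the wall
$$
W=\{x_1=0,\ |x'|\le1/2,\ 2\le y\le3\},
$$
and the flux $q^\ell(x',y)=-\partial_1P^\ell(0^-,x',y)$ on it. This flux is smooth, positive and non-increasing in $y$, and $q^\ell\le q^0$.

\begin{lemm}\label{L:flux}
On $W$ one has $\big|q^\ell-q^0\big(1-b(y)k(x_2/\ell)\big)\big|\le C\sqrt\ell$.
\end{lemm}

\begin{proof}
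On $\Omega^0\setminus\Omega^\ell$ we have $P^0(x,y)\le P^0(x,1/2)\le C\ell$. The maximum principle gives $0\le P^0-P^\ell\le C\ell$ everywhere.

Let $Z\in W$ have height $y_0$, and let $r=\sqrt\ell$. In the half-ball $\bB_r(Z)\cap\{x_1<0\}$, set
$$
V^\pm=q^0(Z)\,\ell\,V_{b(y_0\mp r)}(x_1/\ell,x_2/\ell).
$$
There, $\Omega^\ell=\{\phi(x_1/\ell,x_2/\ell)>b(y)\}$ lies between $\{V^->0\}$ and $\{V^+>0\}$. So $(P^\ell-V^+)_+$ and $(V^--P^\ell)_+$ are subharmonic. They vanish on $\{x_1=0\}$. They are bounded by $C\ell$, since $P^0=q^0(Z)|x_1|+O(r^2)$. Hence they are at most $C(\ell/r)|x_1|$ in the half-ball of radius $r/2$. Take normal derivatives at $Z$ and use $|b'|\le C$.
\end{proof}

For $|x'|\le1/2$, the map $y\mapsto-y+q^\ell(x',y)$ is a decreasing bijection from $[2,3]$ onto an interval $I(x')\subset[-C,C]$. Let $F(\cdot,x')$ be its inverse. We write $\delta^2_zF=F(\cdot+z)-2F+F(\cdot-z)$ for second differences in the first variable.

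\begin{lemm}\label{L:osc}
There is a constant $\sigma\in(0,1)$ such that, for $J$ large, $\ell$ small and $z=\sigma/J$,
$$
\int_{|x'|\le1/2}\int_{\xi\pm z\in I(x')}|\delta_z^2F(\xi,x')|^2\,\mathrm{d}\xi\dx'\ge cJ^{-2}.
$$
\end{lemm}

\begin{proof}
Fix $x'$ and set $\Xi(y)=-y+q^0(x',y)(1-b(y)k)$, with $k=k(x_2/\ell)$. Then
$$
1\le-\Xi'\le C,\qquad\Xi''=\tfrac1{10}b_*q^0kJ\sin Jy+O(1),\qquad|\Xi'''|\le CJ^2 .
$$
The inverse $\tilde F$ of $\Xi$ therefore satisfies $|\tilde F'''|\le CJ^2$, and $|\tilde F''|\ge cJ$ on a subset of $\Xi([9/4,11/4])$ of measure at least $c$. On this subset, $|\delta_z^2\tilde F|\ge(c\sigma^2-C\sigma^3)/J$. Finally, $|F-\tilde F|\le C\sqrt\ell$ by Lemma~\ref{L:flux}.
\end{proof}

\subsection{The motion of the wall}
Since $s<1+n/2$, smooth functions which are constant near $0$ are dense in $H^s(\xT^n)$. Subtracting a constant, we may assume that $h_*$ is smooth and vanishes near $0$. Let $P_*$ be its pressure and $a_*=-\partial_yP_*(0,0^-)>0$.

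Let $\Theta$ be smooth and non-increasing, with $\Theta=5$ on $(-\infty,-6]$, $\Theta(\xi)=-\xi$ on $[-4,-1]$, and $\Theta=0$ on $[0,\infty)$. Given $\eta>0$, define $\lambda$, $h_0$ and $t$ by
\begin{gather*}
H_\eps=\chi\,\Theta(x_1/\eps)+w^\ell,\qquad h_0=h_*+\lambda H_\eps(\cdot/\lambda),\\
\lambda^{1+n/2-s}\eps^{1/2-s}=\eta,\qquad t=\lambda\eps/a_* .
\end{gather*}
Then $\lambda\to0$ as $\eps\to0$. For $\eps$ small we have $0\le H_\eps\le H^\ell$ and, by interpolation between integer exponents, $\|H_\eps\|_{H^s}\le C\eps^{1/2-s}$. Therefore
\begin{equation}\label{data}
\|h_0-h_*\|_{H^s}\le C\eta,\qquad\|\nabla h_0\|_{L^\infty}\le C/\eps .
\end{equation}
Let $f$, $P$ and $u$ be associated with $h_0$ as in Section~\ref{S:obs}.

\begin{lemm}\label{L:wall}
If $|x'|\le1/2$ and $\xi$ is interior to $I(x')$, then $\lambda^{-1}f(t,\lambda\eps\xi,\lambda x')\to F(\xi,x')$ as $\eps\to0$.
\end{lemm}

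\begin{proof}
Set $u_\eps(X)=\lambda^{-2}u(t,\lambda X)$. On any compact set, for $\eps$ small, it solves \eqref{obs} with initial domain $\mathcal O_\eps=\{y<H_\eps\}$. These domains lie in $\Omega^\ell$ and exhaust it.

\emph{Step 1: $u_\eps/\eps\to P^\ell$ locally uniformly.} By contraction and \eqref{time}, $|f(\tau)-h_*|\le6\lambda$ for $\tau\le t$. So $P(\tau)$ lies between the two functions $P_*(x,y\pm6\lambda)$. By the choice of $t$, locally uniformly,
$$
(-6-y)_+-o(1)\le u_\eps/\eps\le(6-y)_++o(1).
$$
By \eqref{nondeg}, $u_\eps$ vanishes on each compact set disjoint from $\overline{\Omega^\ell}$ when $\eps$ is small. The functions $u_\eps/\eps$ are subharmonic, hence relatively compact in $L^1_{\rm loc}$. Any limit is nonnegative and subharmonic, harmonic in $\Omega^\ell$, and zero outside $\overline{\Omega^\ell}$. By the mean value inequality and the positive density of the complement, it tends to $0$ on $\partial\Omega^\ell$. It is therefore $P^\ell$. The convergence is locally uniform: in $\Omega^\ell$ by harmonicity, and near $\partial\Omega^\ell$ by the mean value inequality.

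\emph{Step 2: barriers.} Let $Z=(0,x',y_0)\in W$ and $q=q^\ell(Z)$. In a small ball $\bB_r(Z)$, the set $\mathcal O_\eps$ is the half-space $\{x_1<-\eps y\}$. Let $B_\eps^+$ and $B_\eps^-$ be the unit balls tangent to its boundary at $(-\eps y_0,x',y_0)$, outside and inside this half-space respectively. For $\beta>0$, define two radial $C^1$ functions, away from the centres, as follows.
\begin{itemize}
\item $u_\eps^+$ vanishes within distance $1-\eps\beta$ of the centre of $B_\eps^+$, and $\Delta u_\eps^+$ is the indicator function of the shell of radii $1-\eps\beta$ and $1$.
\item $u_\eps^-$ vanishes beyond distance $1+\eps\beta$ from the centre of $B_\eps^-$, and $\Delta u_\eps^-$ is the indicator function of the shell of radii $1$ and $1+\eps\beta$.
\end{itemize}
On $\overline{\bB_r(Z)}$, the quotients $u_\eps^\pm/\eps$ converge uniformly to functions $\Phi^\pm$, and
\begin{gather*}
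\Phi^+=(\beta+O(r))\dist(\cdot,B_0^+),\qquad\Phi^-=(\beta+O(r))\dist(\cdot,\xR^{n+1}\setminus B_0^-),\\
P^\ell=(q+O(r))(-x_1)_+ .
\end{gather*}

Let $\beta>q$. For $r$ small, $\Phi^+>P^\ell$ on the compact set $\partial\bB_r(Z)\cap\{x_1\le0\}$. By Step 1, $u_\eps\le u_\eps^+$ on $\partial\bB_r(Z)$ for $\eps$ small. Where $u_\eps>u_\eps^+$, we have $\Delta u_\eps=1-\un_{\mathcal O_\eps}\ge\Delta u_\eps^+$. The maximum principle gives $u_\eps\le u_\eps^+$ in $\bB_r(Z)$.

Let $\beta<q$. For $r$ small, $\Phi^-<P^\ell$ on $\partial\bB_r(Z)\cap\overline{B_0^-}$, so $u_\eps^-\le u_\eps$ on $\partial\bB_r(Z)$ for $\eps$ small. Where $u_\eps^->u_\eps$, we have $\Delta u_\eps^-=1-\un_{B_\eps^-}\ge\Delta u_\eps$. Hence $u_\eps^-\le u_\eps$ in $\bB_r(Z)$.

Consequently, for $\eps$ small, $u_\eps(\eps\xi,x',y_0)$ is zero if $\xi>-y_0+q$ and positive if $\xi<-y_0+q$. As $y_0\in[2,3]$ is arbitrary, the lemma follows.
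\end{proof}

\subsection{End of the proof}
Set $h=S_th_0$, $z=\lambda\eps\sigma/J$ and $\mathcal R=\{|x_1|\le C\lambda\eps,\ |x'|\le\lambda/2\}$, a set of measure comparable to $\lambda^n\eps$. By Lemmas~\ref{L:osc} and \ref{L:wall} and Fatou's lemma, for $\eps$ small,
$$
\|\delta_z^2h\|_{L^2(\mathcal R)}\ge c\,\lambda J^{-1}(\lambda^n\eps)^{1/2}.
$$
Split $h=h_{\rm low}+h_{\rm high}$ by a smooth cut-off at frequency $(\lambda\eps)^{-1}$, and set $s'=\min\{s,2\}$. We have $|\nabla h|\le C/\eps$, by \eqref{data} and the maximum principle. Bernstein's inequality and Parseval's identity then give
$$
\|\delta_z^2h_{\rm low}\|_{L^\infty}\le C\lambda J^{-2},\qquad\|\delta_z^2h_{\rm high}\|_{L^2}\le CJ^{-s'}(\lambda\eps)^s\|h\|_{H^s}.
$$
For $J$ large the first contribution is negligible, and we obtain
$$
\|S_th_0\|_{H^s}\ge c\,J^{s'-1}\lambda^{1+n/2-s}\eps^{1/2-s}=c\,J^{s'-1}\eta .
$$
Since $s'>1$, the right side is as large as we wish, while $\|h_0-h_*\|_{H^s}\le C\eta$ and $t\to0$ with $\eps$. This proves norm inflation.

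Finally, consider the sets
$$
\mathcal F_j=\{h_0\in H^s\,;\,\|S_th_0\|_{H^s}\le j\text{ for all }t\le1/j\},\qquad j\ge1 .
$$
The semi-flow is continuous in $L^2$, and the $H^s$ norm is lower semicontinuous on $L^2$. So each $\mathcal F_j$ is closed in $H^s$, and any datum whose solution lies in some $L^\infty(0,T;H^s)$ belongs to one of these sets. They have empty interior, by norm inflation. Baire's theorem completes the proof of Theorem~\ref{T:main}.\qed

\end{document}
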